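# The Broadhurst–Kreimer bound holds to leading order in every depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Broadhurst–Kreimer conjecture predicts the dimension of the space of multiple zeta values of weight $N$ and depth at most $r$. For fixed $r$ the prediction has order $N^{r-1}$. We prove, unconditionally and for every $r$, that the dimension is at most the predicted number plus $O(N^{r-2}\log N)$. The same bound holds for motivic multiple zeta values, and it gives the upper bound in Brown's totally odd conjecture to leading order. The proof shows that even period polynomials concentrate on a subset of the two-torus which defines a triangle-free graph on the circle. We also prove motivic lower bounds of order $N^{r-1}$ in every depth, and the exact predicted upper bound in all depths up to weight 62.

## 1. Introduction

Let $\mathcal Z_N$ be the $\mathbb Q$-span of the multiple zeta values $\zeta(k_1,\dots,k_r)$ of weight $k_1+\dots+k_r=N$. Let $\mathfrak D_r\mathcal Z_N$ be the span of those of depth at most $r$. Write $\mathcal H$ for Brown's algebra of motivic multiple zeta values and $\mathcal A=\mathcal H/(\zeta^{\mathfrak m}(2))$. The period map sends $\mathfrak D_r\mathcal H_N$ onto $\mathfrak D_r\mathcal Z_N$. Put

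$$\mathbb E=\frac{s^2}{1-s^2},\qquad \mathbb O=\frac{s^3}{1-s^2},\qquad \mathbb S=\frac{s^{12}}{(1-s^4)(1-s^6)},$$

$$\sum_{N,r}B(N,r)\,s^Nt^r=\frac{1+\mathbb Et}{1-\mathbb Ot+\mathbb St^2-\mathbb St^4}.$$

Broadhurst and Kreimer [BK] conjectured that $\dim\mathrm{gr}^{\mathfrak D}_r\mathcal Z_N=B(N,r)$. Brown [Br2] stated the motivic version.

Brown also considered the subspace $\mathrm{gr}^{\mathfrak D}_r\mathcal A^{\rm odd}$ spanned by the values with all $k_i\ge3$ odd. He conjectured that its generating series is $1/(1-\mathbb Ot+\mathbb St^2)$, and that its dimension in weight $N$ is the rank of an explicit matrix $C_{N,r}$. The motivic conjecture and the totally odd conjecture are the subject of Li's paper [Li1], our starting point.

For real numbers, lower bounds are transcendence statements. The algebraic content of the conjecture is the upper bound

$$\dim\mathfrak D_r\mathcal Z_N\le\sum_{j\le r}B(N,j).\tag{1}$$

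### Previous results

- When $r\ge N$, (1) is the theorem of Goncharov and Terasoma [DG, Te].
- The motivic conjecture, and hence (1), is known for $r\le3$ by work of Zagier and Goncharov [G1, G2, GKZ, IKZ].
- Goncharov [G3] treats depth four using the cohomology of $GL_4(\mathbb Z)$, assuming a corrected form of Horozov's computation [Ho].
- The predicted upper bound for $\operatorname{rank}C_{N,r}$ is known for $r\le4$ [Ta, DMNW].
- The results of [Li1, Li2, EL] for general depth are conditional. The independence of the period polynomial relations is still listed as a conjecture in [BKS].

The recent proof of the Deligne–Drinfeld conjecture (see [Wi]) does not concern the depth filtration. I know of no earlier upper bound with the predicted leading term in any depth $r\ge5$.

### New results

Put $\gamma_\pm=(3\pm\sqrt3)/6$ and define

$$\sum_{r\ge0}\beta_rt^r=\frac1{1-t+t^2/6},\qquad\text{so that}\qquad \beta_r=\sqrt3\,(\gamma_+^{r+1}-\gamma_-^{r+1}).$$

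The sequence begins $1,1,\frac56,\frac23,\frac{19}{36},\frac5{12}$. Throughout, $r$ is fixed and implied constants depend only on $r$.

**Theorem A.** *For every $r\ge2$,*

$$\dim\mathfrak D_r\mathcal Z_N\le\dim\mathfrak D_r\mathcal H_N\le B(N,r)+O(N^{r-2}\log N).$$

*Here $B(N,r)\sim\beta_{r'}(N/2)^{r-1}/(r-1)!$, where $r'=r$ if $N\equiv r\pmod 2$ and $r'=r-1$ otherwise.*

**Theorem B.** *For every $r\ge2$ and $N\equiv r\pmod2$, the multiple zeta values of weight $N$ and depth at most $r$ span, modulo products, a space of dimension at most*

$$\frac{\gamma_+^r+\gamma_-^r}{r!}\Big(\frac N2\Big)^{r-1}+O(N^{r-2}\log N).$$

*The same holds for motivic multiple zeta values.*

The main term is the one predicted by the conjecture. For $r=2,3$ it is Zagier's $N/6$ and Goncharov's $N^2/48$. For $r=5$ it is $11N^4/69120$.

**Theorem C.** *Let $r\ge2$ and $N=2n+r$. Let $\nu=\binom{n-1}{r-1}$ be the number of totally odd indices of weight $N$ and depth $r$. Then*

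$$\frac{2^r}{3^r-1}-O\Big(\frac1N\Big)\le\frac{\dim\mathrm{gr}^{\mathfrak D}_r\mathcal A_N}{\nu}\le\beta_r+O\Big(\frac{\log N}N\Big),$$

$$\frac1{2^r-1}-O\Big(\frac1N\Big)\le\frac{\operatorname{rank}C_{N,r}}{\nu}\le\frac{\dim\mathrm{gr}^{\mathfrak D}_r\mathcal A^{\rm odd}_N}{\nu}\le\beta_r+O\Big(\frac{\log N}N\Big).$$

Brown's conjectures predict that all three ratios tend to $\beta_r\approx1.37\cdot0.789^r$. Products of single zeta values give only the lower bound $1/r!$.

**Theorem D.** *Inequality (1) holds for $\mathcal H$, and hence for $\mathcal Z$, for all $r$ and all $N\le62$. It holds for all $N$ and $r$ if the algebra $Q$ of §2 has Hilbert series $1/(1-\mathbb Ot+\mathbb St^2)$.*

The last hypothesis is what the Koszulity statement of Enriquez and Lochak [EL] predicts. Our main step, Theorem 6, proves it to leading order in every depth.

**What is not proved.** We do not prove the full conjecture. We do not remove the error term in Theorem A for general $N$, and our lower bounds do not reach the constant $\beta_r$.

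## 2. Reduction to a quadratic algebra

### Period polynomials

Let $P_m$ be the space of rational polynomials

$$f=\sum_{a+b=m,\ a,b\ge1}\lambda_{ab}\,x^{2a}y^{2b}$$

that satisfy

$$f(x,y)=f(x-y,y)-f(x-y,x).\tag{2}$$

These are the restricted even period polynomials. Equation (2) implies $f(y,x)=-f(x,y)$. By the Eichler–Shimura–Manin theorem [KZ], $d_m:=\dim P_m$ equals the dimension of the space of cusp forms of weight $2m+2$ for $SL_2(\mathbb Z)$. Hence

$$\sum_m d_ms^{2m+2}=\mathbb S,\qquad d_m=m/6+O(1).$$

Let $V$ have basis $v_1,v_2,\dots$, with $v_a$ of weight $2a+1$, and let $T$ be its tensor algebra. Identify $f\in P_m$ with $\sum\lambda_{ab}v_av_b\in T$, and put $P=\bigoplus P_m$. Define

$$Q=T/(P),\qquad h=\sum_rh_r(s)t^r=\sum_{N,r}\dim Q_{N,r}\,s^Nt^r,$$

where $N$ is the weight and $r$ is the word length. The algebra $Q$ is the enveloping algebra of $\mathrm{Lie}(V)/(P)$, the Lie algebra called $\mathfrak M_0$ in [EL].

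### Motivic facts

The generator $\sigma_{2a+1}$ of the motivic Lie algebra acts on $\mathcal H$ by a derivation $\partial_a$, which lowers the weight by $2a+1$. Let $T$ act on $\mathcal H$ by $v_a\mapsto\partial_a$. We have $\mathfrak D_0\mathcal H=\mathbb Q$, and we put $\mathfrak D_r=0$ for $r<0$. We use four published facts.

**(M1)** The common kernel of the $\partial_a$ is $\mathbb Q[\zeta^{\mathfrak m}(2)]$ [Br1].

**(M2)** We have $\partial_a\mathfrak D_r\subset\mathfrak D_{r-1}$, and $f\,\mathfrak D_r\subset\mathfrak D_{r-4}$ for every $f\in P$.

Indeed, an element of depth at least $j$ in the motivic Lie algebra lowers the depth filtration by $j$. The element $\sum\lambda_{ab}[\sigma_{2a+1},\sigma_{2b+1}]$ has depth at least four, by the Ihara–Takao relations and the parity theorem. See [Br2] and [Br3, §§1–2].

**(M3)** For $N\ge3$, the pairing $(u,\xi)\mapsto u\xi\in\mathbb Q$ is perfect between $\mathrm{Lie}(V)_N$ and $\mathcal H_N$ modulo products [Br1].

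**(M4)** For an even polynomial $\phi(x)$ and $g\in\mathbb Q[x_1,\dots,x_{r-1}]$, put

$$\phi\circ g=\phi(x_1)\,g(x_2,\dots,x_r)+\sum_{i=1}^{r-1}\phi(x_{i+1}-x_i)\big(g(\dots,\widehat{x_{i+1}},\dots)-g(\dots,\widehat{x_i},\dots)\big),$$

where a hat means that the variable is omitted from $x_1,\dots,x_r$. If $\sum k_i=\sum(2a_i+1)$, then $\partial_{a_r}\cdots\partial_{a_1}\zeta^{\mathfrak m}(k_1,\dots,k_r)$ is the coefficient of $\prod x_i^{k_i-1}$ in

$$x^{2a_1}\circ(x^{2a_2}\circ\cdots(x^{2a_r}\circ1)\cdots).$$

The matrix $C_{N,r}$ consists of these numbers with all $k_i\ge3$ odd [Br2, §§6, 10]. Sign conventions for the $\partial_a$ affect none of the ranks below.

### The reduction

**Proposition 1.** *For all $N$ and $r$,*

$$\dim\mathfrak D_r\mathcal H_N\le\sum_{j\le r}\,[s^Nt^j]\ \frac{1+\mathbb Et}{h^{-1}-\mathbb St^4}.$$

*Proof.* Let $F^j\subset T$ be the span of all products of $p$ elements of $V$ and $q$ elements of $P$, in any order, with $p+4q\ge j$. This is a decreasing multiplicative filtration, finite in each weight. By (M2), $F^j\,\mathfrak D_r\subset\mathfrak D_{r-j}$.

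Choose a graded linear projection $\epsilon:\mathcal H\to\mathbb Q[\zeta^{\mathfrak m}(2)]$. To $\xi\in\mathcal H_N$ attach the linear map $u\mapsto\epsilon(u\xi)$ on $T$. This assignment is injective. Indeed, if $\xi\neq0$, take a word $u$ of maximal weight with $u\xi\ne0$. Then $u\xi\in\mathbb Q[\zeta^{\mathfrak m}(2)]$ by (M1), so $\epsilon(u\xi)\neq 0$.

The linear map amounts to one linear form on each $T_{N-2i}$, for $i\ge0$. Suppose that $\xi\in\mathfrak D_r$. The form with $i=0$ vanishes on $F^{r+1}$. The forms with $i\ge1$ vanish on $F^r$, because $\mathfrak D_0\mathcal H_{2i}=0$. Therefore

$$\dim\mathfrak D_r\mathcal H_N\le\dim(T/F^{r+1})_N+\sum_{i\ge1}\dim(T/F^r)_{N-2i}.$$

The algebra $\mathrm{gr}_FT$ is generated by the classes of $V$ in degree one and of $P$ in degree four. The degree-one generators satisfy the relations of $Q$, because $P\subset F^3$. So $\mathrm{gr}_FT$ is a quotient of the free product of $Q$ with the free algebra on a copy of $P$ placed in degree four. That free product has Hilbert series $1/(h^{-1}-\mathbb St^4)$. ∎

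## 3. Period polynomials on the torus

Let $\mathbb T$ be the unit circle with Haar probability measure. Identify the word $v_{a_1}\cdots v_{a_r}$ with the function $X_1^{a_1}\cdots X_r^{a_r}$ on $\mathbb T^r$. Let $H_{r,n}\subset L^2(\mathbb T^r)$ be the complex span of these functions with all $a_i\ge1$ and $\sum a_i=n$. They form an orthonormal basis of it, so $\dim H_{r,n}=\binom{n-1}{r-1}$.

We extend scalars to $\mathbb C$ and regard $P_m$ as a subspace of $H_{2,m}$, with $X_1=x^2$ and $X_2=y^2$.

Let $W\subset L^2(\mathbb T^r)$ be a finite-dimensional subspace with orthonormal basis $(F_j)$. For a bounded operator $L$, put

$$\operatorname{tr}_WL=\sum_j\langle LF_j,F_j\rangle .$$

This is additive over orthogonal sums. If $L\ge0$, it increases with $W$.

For $\pi\in S_r$, put $X_\pi=(X_{\pi(1)},\dots,X_{\pi(r)})$ and $(\pi F)(X)=F(X_\pi)$.

**Lemma 2.** *Let $r,n\ge2$, and let $q$ be a measurable function on $\mathbb T^r$ with $|q|\le1$. Then*

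$$\operatorname{tr}_{H_{r,n}}(q\,\pi)=\begin{cases}\binom{n-1}{r-1}\int q&\text{if }\pi=1,\\[2pt] O(n^{r-2}\log n)&\text{if }\pi\ne1.\end{cases}$$

*Proof.* The trace equals $\int q\sum_{\mathbf a}\prod_i\chi_i^{a_i}$, where $\chi_i=X_{\pi(i)}/X_i$. This settles the case $\pi=1$.

Otherwise choose $i$ with $j=\pi(i)\ne i$. Then $\pi(j)\neq j$, so

$$\chi=\chi_i/\chi_j=X_j^2/(X_iX_{\pi(j)})$$

is a nontrivial character. Fix the exponents other than $a_i$ and $a_j$; there are at most $n^{r-2}$ choices. The remaining sum is geometric with ratio $\chi$, so its modulus is at most $\min(n,2/|1-\chi|)$. Since $\chi$ is uniformly distributed on $\mathbb T$, this bound has integral $O(\log n)$. ∎

Define

$$\Omega=\{(X_1,X_2)\in\mathbb T^2:\ \operatorname{Re}(X_1\overline{X_2})<-\tfrac12\}.$$

This symmetric set has two properties that drive the proof.

- It has measure $1/3$.
- No three points of $\mathbb T$ are pairwise in $\Omega$, since otherwise $|X_1+X_2+X_3|^2<0$.

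Let $\tau$ be the transposition of the two variables, and put

$$\Pi=1_\Omega\cdot\frac{1-\tau}{2}.$$

This is the orthogonal projection onto the antisymmetric functions supported in $\Omega$. The next two lemmas say that $P_m$ nearly fills the part of $H_{2,m}$ selected by $\Pi$.

**Lemma 3.** *Let $(f_j)$ be an orthonormal basis of $P_m$. Then*

$$\int_{\mathbb T^2\setminus\Omega}\ \sum_j|f_j|^2\le1+\log m .$$

*Proof.* Let $(X_1,X_2)\notin\Omega$. Choose square roots $x,y$ of $X_1,X_2$ making an angle $\theta\in[0,\pi/2]$. The condition on $(X_1,X_2)$ says that $\theta\le\pi/3$. Hence

$$\rho:=|x-y|=2\sin(\theta/2)\le1.$$

For $f\in P_m$, equation (2) and the Cauchy–Schwarz inequality give

$$|f(x,y)|\le2\sum_{a=1}^{m-1}|\lambda_{a,m-a}|\,\rho^{2a}\le2\|f\|\Big(\sum_{a=1}^{m-1}\rho^{4a}\Big)^{1/2}.$$

The sum $\sum_j|f_j|^2$ at a point is the squared norm of evaluation at that point on $P_m$. It is therefore at most $4\sum_a\rho^{4a}$.

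The angle $\theta$ has density $2/\pi$, and $d\rho\ge\frac{\sqrt3}2\,d\theta$ on $[0,\pi/3]$. So the integral is at most

$$\frac{16}{\pi\sqrt3}\sum_{a=1}^{m-1}\frac1{4a+1}\le1+\log m.\qquad∎$$

**Lemma 4.** *Let $P_m^\perp$ be the orthogonal complement of $P_m$ in $H_{2,m}$. Then $\operatorname{tr}_{P_m^\perp}\Pi=O(\log m)$ for $m\ge2$.*

*Proof.* By Lemma 2,

$$\operatorname{tr}_{H_{2,m}}\Pi=\frac{m-1}{6}+O(\log m).$$

Elements of $P_m$ are antisymmetric, so Lemma 3 gives

$$\operatorname{tr}_{P_m}\Pi=\int_\Omega\sum_j|f_j|^2=d_m-O(\log m).$$

Subtract, and use $d_m=m/6+O(1)$. ∎

## 4. The dimension of $Q$

We now compare $Q$ with an algebra whose generators are indexed by $\mathbb T$, two generators commuting when the pair lies in $\Omega$.

Let $G$ be a finite graph. Call two orderings of its vertices *equivalent* if one can be reached from the other by repeatedly swapping consecutive vertices that are joined by an edge. Let $c(G)$ be the number of equivalence classes, with $c(\emptyset)=1$.

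For $X\in\mathbb T^r$, let $G_X$ be the graph on $\{1,\dots,r\}$ in which $i$ and $j$ are joined when $(X_i,X_j)\in\Omega$. It has no triangles.

**Lemma 5.** $\displaystyle\int_{\mathbb T^r}c(G_X)\,dX=r!\,\beta_r$.

*Proof.* We use the inclusion–exclusion argument of Cartier and Foata [CF]. Let $G$ be nonempty and triangle-free. Call a vertex *initial* for a class if some ordering in the class begins with it.

The relative order of two non-adjacent vertices is constant on a class. So the initial vertices of a class are pairwise adjacent, and there are one or two of them.

The classes for which $i$ is initial correspond bijectively to the classes of $G-i$, by deleting $i$.

Suppose that $i$ and $j$ are both initial, and take an ordering in the class that begins with $i$. Every vertex before $j$ is adjacent to $j$, so $j$ can be moved to the second place. Hence, for an edge $\{i,j\}$, the classes with both vertices initial correspond bijectively to the classes of $G-i-j$. It follows that

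$$c(G)=\sum_ic(G-i)-\sum_{\text{edges }\{i,j\}}c(G-i-j).$$

Let $c_r$ be the integral in the statement. The event that $\{i,j\}$ is an edge of $G_X$ has probability $1/3$ and is independent of $G_X-i-j$. Thus

$$c_r=r\,c_{r-1}-\tfrac13\tbinom r2c_{r-2},\qquad c_0=c_1=1.$$

Dividing by $r!$ gives the recursion $\beta_r=\beta_{r-1}-\beta_{r-2}/6$. ∎

For $r\ge1$, say that a power series in $s$ has *type* $(r,\alpha)$ if it involves only exponents $N\equiv r\pmod2$ and differs from $\alpha s^r/(1-s^2)^r$ by

- a polynomial, when $r=1$;
- a series with coefficients $O(N^{r-2}\log N)$, when $r\ge2$.

For $r\ge 2$ and $N\equiv r\pmod 2$, the coefficients of such a series are

$$\alpha\frac{(N/2)^{r-1}}{(r-1)!}+O(N^{r-2}\log N).$$

A product of series of types $(r,\alpha)$ and $(r',\alpha')$ has type $(r+r',\alpha\alpha')$. The series $\mathbb O$ has type $(1,1)$, and $\mathbb S$ has type $(2,1/6)$.

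**Theorem 6.** *For every $r\ge1$, the series $h_r$ has type $(r,\beta_r)$.*

*Proof.* We have $h_0=1$ and $h_1=\mathbb O$. Let $r\ge2$ and $N=2n+r$, and write $H=H_{r,n}$.

*Step 1: the quotient is almost killed by the projections.* Let $K\subset H$ be the orthogonal complement of the part of the ideal $(P)$ lying in $H$. Then $\dim K=\dim Q_{N,r}$.

For $1\le i<r$, let $\Pi_i$ be the projection $\Pi$ acting on the variables $X_i,X_{i+1}$. Let $K_i\subset H$ be the orthogonal complement of the relations placed in positions $i,i+1$. Then $K\subset K_i$.

The space $K_i$ is an orthogonal sum of at most $n^{r-2}$ spaces. Each is a monomial in the other variables times $P_m^\perp$, for some $2\le m\le n$. By Lemma 4,

$$\operatorname{tr}_K\Pi_i\le\operatorname{tr}_{K_i}\Pi_i=O(n^{r-2}\log n).\tag{3}$$

*Step 2: averaging over equivalence classes.* Regard $\pi\in S_r$ as the ordering $(\pi(1),\dots,\pi(r))$, and let $[\pi]_X$ be its class for the graph $G_X$. Define

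$$(MF)(X)=\frac1{|[1]_X|}\sum_{\pi\in[1]_X}F(X_\pi).$$

Then $(MF)(X_\pi)$ is the average of $F(X_{\pi'})$ over $\pi'\in[\pi]_X$. Also

$$\|F\|^2=\frac1{r!}\int\sum_\pi|F(X_\pi)|^2\,dX.\tag{4}$$

So $M$ is an orthogonal projection. For each $X$, it replaces the vector $(F(X_\pi))_\pi\in\mathbb C^{S_r}$ by its projection onto the vectors that are constant on classes.

Consider the Hermitian form $\sum_i\sum_\pi|(\Pi_iF)(X_\pi)|^2$ in this vector. It equals one quarter of the sum of $|F(X_\pi)-F(X_{\pi'})|^2$ over all permitted swaps $\pi\to\pi'$. It therefore depends only on $G_X$, and it vanishes exactly on the vectors that are constant on classes.

There are finitely many graphs on $r$ vertices. By (4), there is consequently a constant $\kappa_r$ such that

$$1-M\le\kappa_r\sum_i\Pi_i\quad\text{on }L^2(\mathbb T^r).\tag{5}$$

*Step 3: the trace of $M$.* Write $M=\sum_\pi q_\pi\,\pi$, where $q_\pi(X)=1/|[1]_X|$ if $\pi\in[1]_X$ and $q_\pi(X)=0$ otherwise. By symmetry and Lemma 5,

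$$\int q_1=\frac1{r!}\int\sum_\pi\frac{dX}{|[\pi]_X|}=\frac1{r!}\int c(G_X)\,dX=\beta_r.$$

Lemma 2 now gives

$$\operatorname{tr}_HM=\beta_r\tbinom{n-1}{r-1}+O(n^{r-2}\log n).\tag{6}$$

*Step 4: the upper bound.* Combining (3), (5) and (6),

$$\dim K=\operatorname{tr}_KM+\operatorname{tr}_K(1-M)\le\operatorname{tr}_HM+\kappa_r\sum_i\operatorname{tr}_K\Pi_i\le\beta_r\tbinom{n-1}{r-1}+O(n^{r-2}\log n).$$

*Step 5: the lower bound.* The exact sequence $P\otimes Q\to V\otimes Q\to Q_{>0}\to0$ gives the Golod–Shafarevich inequality

$$h_r\ge\mathbb O\,h_{r-1}-\mathbb S\,h_{r-2}$$

coefficientwise. By induction, the right side has type $(r,\beta_{r-1}-\beta_{r-2}/6)=(r,\beta_r)$. ∎

## 5. Proofs of the upper bounds

*Proof of Theorem A.* Write

$$\frac1{h^{-1}-\mathbb St^4}=\sum g_rt^r,\qquad\frac1{1-\mathbb Ot+\mathbb St^2-\mathbb St^4}=\sum b_rt^r.$$

Then

$$g_r=h_r+\mathbb S\sum_{i+j=r-4}h_ig_j,\qquad b_r=\mathbb O\,b_{r-1}-\mathbb S\,b_{r-2}+\mathbb S\,b_{r-4}.$$

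By induction, the last term in each formula has coefficients $O(N^{r-3})$. Together with Theorem 6, this shows that $g_r$ and $b_r$ both have type $(r,\beta_r)$.

Since $\mathbb E=\mathbb O/s$, the series $s\,\mathbb E\,g_{r-1}$ and $s\,\mathbb E\,b_{r-1}$ both have type $(r,\beta_{r-1})$. As $B(N,r)=[s^N](b_r+\mathbb E\,b_{r-1})$, we obtain the stated asymptotics of $B(N,r)$, and also

$$[s^N](g_r+\mathbb E\,g_{r-1})=B(N,r)+O(N^{r-2}\log N).$$

This is the term $j=r$ in Proposition 1. The terms with $j<r$ contribute $O(N^{r-2})$. ∎

The upper bounds in Theorem C follow at once, because

$$\dim\mathrm{gr}^{\mathfrak D}_r\mathcal A_N^{\rm odd}\le\dim\mathrm{gr}^{\mathfrak D}_r\mathcal A_N\le\dim\mathfrak D_r\mathcal H_N.$$

*Proof of Theorem B.* It suffices to treat the motivic case. Let $\ell(N,r)$ be the dimension of $\mathrm{Lie}(V)/(P)$ in weight $N$ and length $r$.

By (M2), the space $\mathfrak D_r\mathcal H_N$ is killed by all Lie words of length greater than $r$. It is also killed by the length $r$ part of the Lie ideal generated by $P$. The Lie words of weight $N$ and length less than $r$ span a space of dimension $O(N^{r-2})$. By (M3), the dimension we want is therefore at most $\ell(N,r)+O(N^{r-2})$.

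The Poincaré–Birkhoff–Witt theorem gives

$$\log h=\sum_{N,r}\ell(N,r)\sum_{k\ge1}\frac{s^{kN}t^{kr}}{k},$$

so $\ell(N,r)\le[s^Nt^r]\log h$.

The series $[t^r]\log h$ is a polynomial in $h_1,\dots,h_r$, homogeneous of degree $r$ when $h_j$ has degree $j$. By Theorem 6 it has type $(r,\alpha)$, where

$$\alpha=[t^r]\log\frac1{(1-\gamma_+t)(1-\gamma_-t)}=\frac{\gamma_+^r+\gamma_-^r}r.\qquad∎$$

## 6. Proof of the lower bounds

We reduce the depth-graded action modulo small primes. This is in the spirit of Deligne's treatment of roots of unity of small order [De].

Let $R'$ be the span of the monomials $\prod x_i^{2a_i}$ with all $a_i\ge1$. Define a linear map $\Phi:R'\to\mathbb Q[x_1,\dots,x_r]$ by

$$\Phi\Big(\prod x_i^{2a_i}\Big)=x^{2a_1}\circ(\cdots(x^{2a_r}\circ1)\cdots).$$

Let $\Phi_n$ be its part of degree $2n$, and let $N=2n+r$.

A word of length $r$ and weight $N$ in the $\partial_a$ defines a linear form on $\mathfrak D_r\mathcal H_N$. This form vanishes on $\mathfrak D_{r-1}\mathcal H_N$ by (M2), and on multiples of $\zeta^{\mathfrak m}(2)$ by (M1). So (M4) gives

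$$\dim\mathrm{gr}^{\mathfrak D}_r\mathcal A_N\ge\operatorname{rank}\Phi_n,\qquad\dim\mathrm{gr}^{\mathfrak D}_r\mathcal A_N^{\rm odd}\ge\operatorname{rank}C_{N,r}.$$

Induction on $r$ in (M4) shows that

$$\Phi F=F(x_1,\dots,x_r)+\sum_u\pm F(u_1,\dots,u_r).\tag{7}$$

Here the sum is finite and independent of $F$. Each $u$ is an ordered $\mathbb Z$-basis of the linear forms in $x_1,\dots,x_r$, and **at least one entry of $u$ is a difference $x_j-x_i$**. Indeed, the only term without such an entry comes from choosing the first summand of $\phi\circ g$ at every step.

### Reduction modulo 3

Let $p=3$, and put

$$R=\mathbb F_p[x_1,\dots,x_r],\qquad\Gamma=GL_r(\mathbb F_p),\qquad L=\operatorname{Frac}R,\qquad L'=\mathbb F_p(x_1^2,\dots,x_r^2).$$

All substitutions in (7) lie in $\Gamma$. Hence $\Phi$ is linear over the ring of invariants $D=R^\Gamma$, and it extends to an $L^\Gamma$-linear map $L'\to L$. The reduction of $R'$ is a $D$-module that spans $L'$ over $L^\Gamma$.

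Let $W$ be the $\mathbb F_p$-span of the $x_i$, and fix a nonzero linear form $\mu$ on $W$. Let $\mathcal B$ be the set of ordered bases $b$ of $W$ with $\mu(b_i)=1$ for all $i$. Every ordered basis determines a unique nonzero linear form equal to $1$ on it, and $\Gamma$ is transitive on nonzero forms. Therefore

$$|\mathcal B|=\frac{|\Gamma|}{p^r-1}.$$

Any ordered basis $b$ gives an $L^\Gamma$-embedding $e_b:L\to L$, defined by $F\mapsto F(b)$. Two of these agree on $L'$ exactly when the bases agree up to the signs of their entries. By Dedekind's lemma, distinct restrictions to $L'$ are linearly independent over $L$.

For $b\in\mathcal B$, formula (7) gives

$$e_b\circ\Phi=e_b+\sum\pm e_{b'}\quad\text{on }L',$$

where each $b'$ has an entry $b_j-b_i\in\ker\mu$. No such $b'$ agrees up to signs with a member of $\mathcal B$. Distinct members of $\mathcal B$ do not agree up to signs either.

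So the maps $e_b\circ\Phi$, for $b\in\mathcal B$, are linearly independent over $L$. They factor through $\Phi(L')$, and therefore

$$\dim_{L^\Gamma}\Phi(L')\ge|\mathcal B|.$$

It follows that $\Phi(R')$ modulo 3 contains a free graded $D$-module of rank $|\mathcal B|$, with generators of even degree.

By Dickson's theorem [Di], $D$ is a polynomial ring on generators of degrees $p^r-p^i$, for $0\le i<r$. These degrees have product $|\Gamma|$ and greatest common divisor $2$. So

$$\dim D_{2n}=\frac{2\,(2n)^{r-1}}{(r-1)!\,|\Gamma|}+O(n^{r-2}).$$

The rank over $\mathbb Q$ is at least the rank modulo 3. Hence

$$\operatorname{rank}\Phi_n\ge\frac{2^r}{3^r-1}\cdot\frac{n^{r-1}}{(r-1)!}-O(n^{r-2}).$$

### Reduction modulo 2

Squaring is additive modulo 2. In the variables $X_i=x_i^2$, the map $\Phi$ therefore becomes a map

$$X_1\cdots X_r\,\mathbb F_2[X]\longrightarrow\mathbb F_2[X]$$

given by the same formula (7).

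Repeat the argument above with $p=2$, with the $X_i$ in place of the $x_i$, and with $L'=L$. The Dickson degrees now have greatest common divisor $1$. In degree $n$ in the $X_i$, we obtain rank at least

$$\frac1{2^r-1}\cdot\frac{n^{r-1}}{(r-1)!}-O(n^{r-2}).$$

The matrix $C_{N,r}$ modulo 2 is obtained from this map by discarding the coefficients of monomials that omit some $X_i$. There are $O(n^{r-2})$ such monomials, so the same lower bound holds for $\operatorname{rank}C_{N,r}$. This completes the proof of Theorem C. ∎

## 7. The exact bound

The second assertion of Theorem D is immediate from Proposition 1. For the first, it suffices to show that $h$ agrees with $1/(1-\mathbb Ot+\mathbb St^2)$ in weights at most 62.

We use a result on periods found in the recent papers of Lam [La] and Wang [Wa]. We include its short proof.

**Lemma 7.** *For any $d_m$ distinct integers $a$ with $1\le a<m/2$, the coordinates $\lambda_{a,m-a}$ are linearly independent on $P_m$.*

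*Proof.* Put $k=2m+2$ and $d=d_m$. Under the period isomorphism [KZ], the coordinate $\lambda_{a,m-a}$ is a nonzero multiple of the following functional on cusp forms of weight $k$:

$$g\longmapsto\int_0^\infty g(iy)\,y^{2a}\,dy=\pm2\int_1^\infty g(iy)\,y^m\,\psi\big((m-2a)\log y\big)\,dy.$$

Here $\psi=\cosh$ if $4\mid k$, and $\psi=\sinh$ otherwise.

A nonzero real combination of $d$ of the kernels $\psi((m-2a)\log y)$ is an even or odd exponential sum in $\log y$ with at most $2d$ terms. Such a sum has at most $2d-1$ real zeros, so at most $d-1$ zeros with $y>1$.

The real cusp forms of weight $k$ are the forms $\Delta^dE_4^{e}E_6^{e'}q(j)$, where $e,e'$ are fixed and $q$ is a real polynomial of degree less than $d$. At $iy$ with $y>1$, the factor $\Delta^dE_4^{e}E_6^{e'}$ is positive and $j$ is strictly increasing.

We can therefore choose $g\neq0$ with exactly the same sign changes as the given combination. The corresponding integral is then nonzero. ∎

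Order the letters so that $v_1>v_2>v_3>v_5$ are the four largest. Order words of the same weight and length lexicographically. Let $\mathcal R$ be the set of leading words of nonzero homogeneous elements of $P$. It has $d_m$ elements of weight $2m+2$.

For $m\le28$ we have $d_m\le4$. Moreover:

- $d_m\ge1$ requires $m=5$ or $m\ge7$;
- $d_m\ge2$, $d_m\ge3$ and $d_m\ge4$ require $m\ge11$, $m\ge17$ and $m\ge23$ respectively.

By Lemma 7, the leading words for $m\le28$ are the $v_av_{m-a}$, where $a$ runs over the first $d_m$ terms of $1,2,3,5$. In each case $m-a\notin\{1,2,3,5\}$.

Suppose that $v_av_b$ and $v_bv_c$ both lie in $\mathcal R$. By the previous paragraph, $a+b\ge29$ or $b+c\ge29$. Hence $v_av_bv_c$ has weight at least 63.

So there are no overlaps in weights at most 62. By the diamond lemma [Be], the words with no subword in $\mathcal R$ form a basis of $Q$ in those weights. Call these words *normal*.

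A letter followed by a normal word is either normal, or is an element of $\mathcal R$ followed by a normal word. Since there are no overlaps, every word of the latter kind arises in this way, and it arises exactly once. Thus

$$h=1+\mathbb Ot\,h-\mathbb St^2h$$

in weights at most 62. Proposition 1 now gives Theorem D. ∎
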